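\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\gl}{{\mathfrak{gl}}}
\newcommand{\al}{\alpha}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dlog}{\operatorname{dlog}}

\begin{document}
\title{Networks for all the clusters of the $A_r$ $T$-system}
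\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe by networks all the clusters in the cluster algebra of the $A_r$ $T$-system, for every $r$. Up to a non-zero constant, each cluster variable is a single determinant and the value of a tree-shaped tensor network, and each cluster monomial is the value of a single planar network, an $SL_{r+1}$ web. The proof applies to every Grassmannian. There it establishes, up to normalization, the conjecture of Fraser and Pylyavskyy that cluster monomials are both web and forest invariants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $A_r$ $T$-system is the recursion
\begin{equation}\label{Tsys}
T_{\al,j,\tau+1}T_{\al,j,\tau-1}=T_{\al,j+1,\tau}T_{\al,j-1,\tau}+T_{\al+1,j,\tau}T_{\al-1,j,\tau}\qquad(1\le\al\le r)
\end{equation}
with $T_{0,j,\tau}=T_{r+1,j,\tau}=1$. Its admissible sets of initial data are clusters of a cluster algebra \cite{DK}. Di Francesco \cite{DF} solved it for all such data, by writing each $T_{\al,j,\tau}$ as a determinant that counts non-intersecting paths on a network.

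These data are only a small part of the cluster algebra. A mutation at a site where \eqref{Tsys} does not apply gives a variable that is not one of the $T$'s. Repeating such mutations produces arbitrarily large exchange relations. The conclusion of \cite{DF} asks whether these other clusters are also described by networks.

The question has since taken a precise form. The algebra is governed by Scott's cluster structure on the Grassmannians $Gr(k,n)$ with $k=r+1$ \cite{Sc}, and the natural networks are tensor diagrams for $SL_k$. For $k=3$, Fomin and Pylyavskyy \cite[Conjectures 9.3 and 10.1]{FP} predicted that a cluster monomial is given both by a planar diagram and by a forest. Fraser and Pylyavskyy \cite[Section 8]{FrP} conjectured the same for all $k$, with cluster variables given by trees. Fraser \cite{Fr} treated $Gr(3,9)$ and $Gr(4,8)$, which have finite mutation type, and variables of low degree are studied in \cite{BCG,ZTZ}. General theorems on positivity \cite{LS} and categorification \cite{JKS} cover all clusters, but they do not produce diagrams.

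In this paper we prove that both diagrams exist, for all $k$ and $n$, up to a non-zero constant factor (Theorem \ref{main}). Both are expansions of one determinant, which we attach to each cluster variable. That determinant is in turn specified by a periodic subset of $\Z$, generalizing the index set of a Pl\"ucker coordinate.

The paper proceeds as follows.

Section 2 sets up diagrams and determinants, states the main theorem, and illustrates it for $A_1$ and $A_2$.

In Section 3 we attach to each cluster variable a periodic sequence and a configuration of subspaces. The input is the categorification of Jensen, King and Su \cite{JKS}, reduced modulo its central parameter.

Section 4 places this configuration on a rigid closed path of flags. Deodhar's parametrization \cite{De} of the path turns the determinant into a tree.

Section 5 identifies the same determinant with an extreme coefficient of a planar network. A Frobenius splitting argument, in the manner of Mathieu (see \cite[Chapter 4]{BK}), shows that it is not zero.

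In Section 6 we follow mutations with a Poisson bracket, and prove that the determinant is the cluster variable.

Section 7 returns to the $T$-system, and Section 8 lists what remains open.

\section{Tensor diagrams and determinants}

\subsection{The $T$-system and the Grassmannian}
Let $2\le k\le n-2$ and $V=\C^k$. Let $R$ be the ring of $SL(V)$-invariant polynomials in $v_1,\dots,v_n\in V$. It is factorial, and is generated by the Pl\"ucker coordinates $\Delta_I$, where $I\subset\Z/n$ has $k$ elements. A multihomogeneous element has degree $d_j$ in $v_j$, with $\sum_j d_j=kd$. We call $d$ its \emph{rank}.

The ring $R$ is a cluster algebra \cite{Sc}, with frozen variables $\Delta_{[j+1,j+k]}$ and an initial cluster of Pl\"ucker coordinates. An \emph{extended cluster} consists of $(k-1)(n-k-1)$ cluster variables and the $n$ frozen ones. A \emph{variable} is a member of an extended cluster, and a \emph{cluster monomial} is a monomial in one extended cluster.

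For $k=r+1$, $0\le\al\le k$, $0\le j\le n-k$ and $s\in\Z$, put
\begin{equation}\label{Tdelta}
T_{\al,j,2s+j-\al}=\Delta_{[s+1,\,s+k-\al]\,\cup\,[s+k-\al+j+1,\,s+k+j]}.
\end{equation}
Then \eqref{Tsys} is a three-term Pl\"ucker relation, and the values at $\al=0,k$ and at $j=0,n-k$ are frozen. Setting the frozen variables to $1$ gives the cluster algebra of the $T$-system in the strip $0\le j\le n-k$. A finite sequence of mutations in the unrestricted system involves finitely many sites, so it takes place in such a strip. It is therefore enough to study $R$.

Besides the Laurent phenomenon, we use two known facts. First, the variables are irreducible and pairwise non-proportional \cite{GLS}. Second, let $\partial_{ij}$ be the derivation that replaces $v_j$ by $v_i$. Up to sign, the standard Poisson bracket on $R$ is
\begin{equation}\label{bracket}
\{f,g\}=\sum_{i<j}\big(\partial_{ij}f\,\partial_{ji}g-\partial_{ji}f\,\partial_{ij}g\big).
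\end{equation}
It is compatible with the cluster structure \cite{GSV,GL}. This means that in any extended cluster $\{x_a,x_b\}$ is a constant multiple of $x_ax_b$. Moreover, if $\hat y_b$ is the ratio of the two exchange monomials of $x_b$, then for mutable $a,b$ the bracket $\{x_a,\hat y_b\}$ vanishes exactly when $a\ne b$.

\subsection{Diagrams}
We follow \cite{CKM}. A \emph{tensor diagram} is an oriented graph drawn in a disk with boundary vertices $1,\dots,n$. Each edge has a label $a\in[0,k]$ and carries $\Lambda^aV$. Edges leaving the boundary vertex $j$ are \emph{legs}; they have label $1$ and carry $v_j$. A trivalent vertex either merges two edges by the exterior product or splits one by the coproduct. An edge labelled $0$ or $k$ may stop at a univalent vertex. Contraction gives an element of $R$, which we consider up to sign.

A diagram without crossings is a \emph{web}. A diagram is a \emph{tree} or a \emph{forest} if it becomes one when the legs at each boundary vertex are separated.

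Our diagrams come from operators on $\Lambda(\C^d\otimes V)=(\Lambda V)^{\otimes d}$, whose factors we draw as $d$ horizontal wires. Multiplication by $\psi_a(v_j)=e_a\otimes v_j$ attaches a leg to wire $a$. A matrix unit $E_{ab}$ acts as a derivation, and $E_{ab}^{(m)}=E_{ab}^m/m!$ is a \emph{rung} of label $m$ from wire $b$ to wire $a$. If we apply a product of such operators to $1$ and take the top degree coefficient, we get either zero or the value of the corresponding diagram.

\subsection{Determinants}
\begin{defn}
A \emph{configuration} $U$ is a list of subspaces $U_j\subset\C^d$ of dimensions $d_j$, $1\le j\le n$, with $\sum_j d_j=kd$. We define $D(U)\in R$, up to a non-zero constant, as the determinant of
\[
\textstyle\bigoplus_jU_j\longrightarrow\C^d\otimes V,\qquad (w_j)\longmapsto\sum_j w_j\otimes v_j .
\]
\end{defn}

This is a determinantal semi-invariant in the sense of Schofield \cite{Sch}. Up to a constant, $D(U\oplus U')=D(U)D(U')$.

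Let $u_j$ span $\Lambda^{d_j}U_j$, and let $u=u_1\otimes\dots\otimes u_n$. Then $D(U)=\mathsf D(u)$, where $\mathsf D:\Lambda^{kd}(\C^d\otimes\C^n)\to R$ is the linear map that substitutes $v_j$ for the $j$-th basis vector of $\C^n$. For $X\in\gl_d$, let $X^{(j)}$ be its action on the $j$-th tensor factor and let $X^{\rm tot}=\sum_jX^{(j)}$. We have
\begin{equation}\label{equiv}
\mathsf D\circ X^{\rm tot}=k\operatorname{tr}(X)\,\mathsf D .
\end{equation}

Let $\cS=\bigoplus_e\cS_e$ be the ring of $SL_d$-invariant sections of the powers of $\cO(1,\dots,1)$ on $\prod_jGr(d_j,d)$. By the first fundamental theorem for $SL_d$, the coefficients of $\mathsf D(u)$, as a polynomial in the $v_j$, span $\cS_1$. So configurations with the same dimensions have linearly independent determinants if and only if they define independent functionals on $\cS_1$.

A configuration is \emph{stable} if $\sum_j\dim(W\cap U_j)<k\dim W$ for all $0\neq W\subsetneq\C^d$. It is \emph{polystable} if it is a direct sum of stable ones. A morphism between stable configurations is zero or invertible, and their endomorphisms are scalars. For polystable $U$ the orbit $SL_d\cdot u$ is closed, and non-isomorphic polystable configurations are separated by $\cS$ \cite{Ki}.

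\begin{lemma}\label{consec}
If $U$ is polystable, there are invariants of two consecutive degrees that do not vanish at $u$.
\end{lemma}
\begin{proof}
The degrees of the invariants not vanishing at $u$ form a non-trivial semigroup. Let $e$ be their greatest common divisor, and let $\zeta^e=1$. No invariant separates $u$ from $\zeta u$, so $\zeta u=gu$ for some $g\in SL_d$. This $g$ is an automorphism of $U$. The automorphism group is a product of general linear groups, one for each type of stable summand, and it acts on $u$ by $\det^k$. Hence $\zeta=1$ and $e=1$.
\end{proof}

\subsection{The main theorem}
\begin{thm}\label{main}
Let $2\le k\le n-2$. The following hold up to non-zero constant factors.
\begin{enumerate}
\item Every variable $x$ of $R$ equals $D(U_x)$ for a stable configuration $U_x$. The subspaces of $U_x$ have bases with entries in $\{0,\pm1\}$.
\item Every variable is the value of a tree. Hence every cluster monomial is the value of a forest.
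\item Every cluster monomial is the value of a single web.
\end{enumerate}
\end{thm}

\begin{example}[$A_1$ and $A_2$]\label{ex}
For $d=1$, take $U_j=\C$ if $j\in I$ and $U_j=0$ otherwise. Then $D(U)=\Delta_I$. This accounts for all solutions \eqref{Tdelta}, and for all variables when $k=2$.

For $k=3$ and $n=6$, take $U_1=U_2=\C e_1$, $U_3=U_4=\C e_2$ and $U_5=U_6=\C(e_1+e_2)$. Up to sign,
\[
D(U)=\Delta_{125}\Delta_{346}-\Delta_{126}\Delta_{345}=\det(v_1\times v_2,\,v_3\times v_4,\,v_5\times v_6).
\]
This is a cluster variable which is not of the form \eqref{Tdelta}. The last expression displays it as a tree.
\end{example}

\section{From cluster variables to periodic sequences}

\subsection{Strands and crossings}
\begin{defn}
A \emph{sequence of rank $d$} is a subset $I\subset\Z$ of period $nd$, with $kd$ elements in each period, whose translates $I-an$ ($a\in\Z/d$) are distinct. These translates are its \emph{strands}. A strand \emph{rises} at $j$ if it contains $j$.

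At time $j$, a strand $A$ is \emph{above} a different strand $A'$ if the least integer $>j$ in their symmetric difference lies in $A$. A \emph{crossing} is a pair of strands, together with $j\in[1,n]$, whose order is different at times $j-1$ and $j$.
\end{defn}

This is the lexicographic order used for Lorenz braids \cite{BW}. At time $j-1$, the strands rising at $j$ are on top. Two strands can cross at $j$ only if exactly one of them rises at $j$. Two distinct sequences of rank one have two crossings exactly when they are weakly separated in the sense of \cite{LZ}.

\begin{prop}\label{words}
Each variable $x$ of rank $d$ determines a sequence $I_x$ of rank $d$ with the following properties.
\begin{enumerate}
\item Exactly $d_j$ strands rise at $j$, and there are $d^2-1$ crossings.
\item The sequences of two distinct variables have no common strand.
\item If $x\neq x'$ lie in one extended cluster, there are $2dd'$ crossings between a strand of $I_x$ and a strand of $I_{x'}$.
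\end{enumerate}
\end{prop}

For the variable of Example \ref{ex}, the sequence is $\{1,2,5,6,9,10\}+12\Z$. Its two strands cross at $j=2,4,6$.

\subsection{Chains of lattices}
Let $\cO=\C[[t]]$ and $K=\C((t))$. A \emph{chain} $M$ of rank $d$ is a sequence of $\cO$-lattices in $K^d$ with
\[
tM_j\subset M_{j-1}\subset M_j,\qquad M_{j+n}=t^{-k}M_j .
\]
Chains are the Cohen--Macaulay modules over the algebra of \cite{JKS}. We use the following result of that paper.

\begin{thm}[\cite{JKS}]\label{jks}
Each variable $x$ corresponds to an indecomposable chain $M=M_x$ of the same rank, with $\dim M_j/M_{j-1}=d_j$. Distinct variables give non-isomorphic chains. If $x$ and $x'$, possibly equal, lie in one extended cluster, then $\Ext^1(M_x,M_{x'})=0$.
\end{thm}

\begin{proof}[Proof of Proposition \ref{words}]
Put $\bar M_j=M_j/tM_j$. Inclusion and multiplication by $t$ induce maps
\[
\xi:\bar M_{j-1}\to\bar M_j,\qquad \eta:\bar M_j\to\bar M_{j-1},
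\]
with $\ker\xi=\operatorname{im}\eta$ and $\ker\eta=\operatorname{im}\xi$. For any two chains there is an exact sequence
\begin{equation}\label{ses}
0\to\Hom(M,M')/t\to\Hom(\bar M,\bar M')\to\Ext^1(M,M').
\end{equation}
Its first term has dimension $dd'$.

Let $M=M_x$. By \eqref{ses}, $\End\bar M$ is a quotient of the local ring $\End M$. So $\bar M$ is an indecomposable module over a string algebra, and is a string or a band module \cite{GP,BR}. A string violates the conditions on kernels at its ends, so $\bar M$ is a band.

Explicitly, there are a sequence $I_x$ of rank $d/m$ and an invertible Jordan block of size $m$, for some divisor $m$ of $d$. Each $\bar M_j$ has one summand $\C^m$ for each strand. For a strand rising at $j$, $\eta$ identifies its summands at times $j$ and $j-1$, and $\xi$ is zero. For the other strands, $\xi$ identifies them and $\eta$ is zero. The Jordan block is the monodromy around the band.

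We compute maps between two such modules, as in \cite{Kr}. Let $\phi_j$ be the component of a map at time $j$ from a strand $A$ to a strand $A'$. The conditions at $j$ are:
\begin{itemize}
\item $\phi_j=\phi_{j-1}$, if both strands rise or neither does;
\item $\phi_{j-1}=0$, if only $A$ rises;
\item $\phi_j=0$, if only $A'$ rises.
\end{itemize}
So there is one free block for each crossing at which $A$ passes from above to below $A'$. For $A=A'$ there are, in addition, the maps that intertwine the monodromies.

If $I_x$ has $g$ crossings, then \eqref{ses} gives $d^2=m^2g+m$. Since $m$ divides $d$, this forces $m=1$ and $g=d^2-1$, which proves (1).

Suppose that $I_x$ and $I_{x'}$ share a strand. Then $\Hom(\bar M,\bar M')$ has dimension $d^2$ or $d^2-1$, according as the monodromies agree or not. By \eqref{ses} they agree, and an isomorphism $\bar M\simeq\bar M'$ lifts to $M\simeq M'$. This proves (2).

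In case (3), \eqref{ses} gives $dd'$ crossings in each of the two directions.
\end{proof}

\subsection{The configuration of a variable}
\begin{prop}\label{config}
For each variable $x$ there are complete flags $G_0,\dots,G_n=G_0$ in $\C^d$ with the following properties.
\begin{enumerate}
\item For each $j$ there is a basis of $\C^d$ indexed by the strands of $I_x$. It is adapted to $G_{j-1}$ when listed from the top at time $j-1$, and to $G_j$ when listed from the top at time $j$.
\item The $d_j$-dimensional members $U_j$ of the flags $G_{j-1}$ form a stable configuration $U_x$.
\item The isomorphism class of $U_x$ determines the strands of $I_x$.
\end{enumerate}
\end{prop}
\begin{proof}
We first work over $K$.

\emph{The flags.} Lift the strand basis of each $\bar M_j$ to a basis of $M_j$, periodically. Let $E_j$ be the coordinate flag for the order at time $j$. Let $N_j^+$ and $N_j^-$ be the upper and lower unitriangular groups for that order. Let $\epsilon$ be the diagonal matrix with entry $t$ on the strands rising at $j$ and $1$ elsewhere. By block elimination, the matrix of $M_{j-1}\subset M_j$ is $P\epsilon P'$, with $P\equiv P'\equiv1$ modulo $t$.

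Let $G_j$ be a flag that reduces to $E_j$ in $\bar M_j$. In the basis of $M_j$ it can be written uniquely as
\[
G_j=Pgg'E_j,\qquad g\in N_j^-\cap N_{j-1}^-,\quad g'\in N_j^-\cap N_{j-1}^+,\quad g\equiv g'\equiv1\bmod t .
\]
Define $G_{j-1}=PgE_{j-1}$. Since $g'$ fixes $E_{j-1}$, the columns of $Pgg'$ satisfy (1). The subspace $U_j$ reduces in $\bar M_j$ to the span of the strands rising at $j$.

In the basis of $M_{j-1}$ we have $G_{j-1}=P'^{-1}(\epsilon^{-1}g\epsilon)E_{j-1}$. The conjugation multiplies by $t$ the entries that join a rising to a non-rising strand, and leaves the others unchanged. So $G_{j-1}$ reduces to $E_{j-1}$.

Now take two choices of $G_j$ that agree modulo $t^a$, where $a\ge1$. Their difference modulo $t^{a+1}$ has one entry for each pair of strands. In passing to $G_{j-1}$, the entry is kept if both strands rise at $j$ or neither does, and is zero otherwise. Any two strands differ within $nd$ steps. So the $d$-th iterate of the map $G_n\mapsto G_0$ is a $t$-adic contraction, and the map has a fixed point. This gives closed flags satisfying (1).

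\emph{Proof of (3).} For a word $\omega$ in $0$ and $1$, consider the strands whose indicator functions, read from $j+1$ on, begin with a word $\ge\omega$. Let $G_j^\omega$ be the corresponding member of $G_j$. By (1),
\[
G_{j-1}^{1\omega}=U_j\cap G_j^\omega,\qquad G_{j-1}^{0\omega}=U_j+G_j^\omega .
\]
Thus $U$ determines all the $G_j^\omega$, and hence the flags and the strands. In particular, every endomorphism of $U$ preserves the flags.

\emph{Stability.} Let $W\subset K^d$, and let $\bar W_j\subset\bar M_j$ be the reduction of $W\cap M_j$. Write $\bar M_j=\bar M_j^1\oplus\bar M_j^0$, according as the strands rise at $j$ or not. Put
\[
r_j=\dim\,(W\cap M_j)/(W\cap M_{j-1})=\dim W-\dim(\bar W_j\cap\bar M_j^0).
\]
Then $\dim(W\cap U_j)\le\dim(\bar W_j\cap\bar M^1_j)\le r_j$, and $\sum_j r_j=k\dim W$.

Suppose that equality holds for all $j$. Then $\bar W_j$ is the direct sum of its intersections with $\bar M_j^1$ and $\bar M_j^0$. The map $\eta$ identifies the first with $\bar W_{j-1}\cap\ker\xi$, and the second is $\xi(\bar W_{j-1})$. Call a strand a \emph{pivot} of $\bar W_j$ if it is the lowest strand occurring in some vector of $\bar W_j$. It follows that $\bar W_{j-1}$ and $\bar W_j$ have the same pivots. Translation by $n$ permutes the strands cyclically, so either no strand is a pivot or all are. Thus $W=0$ or $W=K^d$.

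So $U$ is stable over $K$. An endomorphism acts on the line of $G_0$ by a scalar in $K$, and by stability it equals that scalar. Over an algebraic closure $\bar K$, the Harder--Narasimhan filtration and the socle are Galois invariant. Therefore $U$ is polystable over $\bar K$ with only scalar endomorphisms, which means that it is stable. Finally we choose an isomorphism of fields $\bar K\simeq\C$.
\end{proof}

For a cluster monomial $x=\prod_i x_i^{a_i}$ we put $U_x=\bigoplus_iU_{x_i}^{\oplus a_i}$. It is polystable. By Propositions \ref{words}(2) and \ref{config}(3), distinct cluster monomials give non-isomorphic configurations.

\section{Rigid galleries and trees}

\subsection{Galleries}
A \emph{gallery} of type $(i_1,\dots,i_L)$ is a list of complete flags $F_0,\dots,F_L$ in $\C^d$ such that $F_{l-1}$ and $F_l$ agree except possibly in dimension $i_l$. A step is \emph{trivial} if $F_{l-1}=F_l$. The \emph{length} is the number of non-trivial steps. The gallery is \emph{closed} if $F_L=F_0$. It \emph{carries} $U$ if there are marks $l(1)\le\dots\le l(n)$ such that $U_j$ is a member of $F_{l(j)}$.

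Let $\fb_l\subset\gl_d$ be the stabilizer of $F_l$, let $\fn_l$ be its nilradical, and put $\nu=d(d-1)/2$.

\begin{lemma}\label{smooth}
Near a closed gallery with $\bigcap_l\fn_l=0$, the variety of closed galleries of the same type is smooth. The loci $F_{l-1}=F_l$ form a normal crossing divisor. The dimension of the stratum through the gallery is its length.
\end{lemma}
\begin{proof}
All galleries of this type form a tower of $\mathbb P^1$-bundles over the flag variety, in which these loci have normal crossings. The stratum through a gallery of length $\ell$ has dimension $\nu+\ell$.

At a non-trivial step $l$ we can move $F_l,\dots,F_L$ by any element of the parabolic subalgebra $\fb_{l-1}+\fb_l$, and stay in the stratum. The hypothesis says that $\sum_l\fb_l=\gl_d$. So the $\nu$ equations $F_L=F_0$ are transversal on the stratum.
\end{proof}

\begin{defn}
A closed gallery is \emph{rigid} if, for some $s$, its length is $d^2-s$ and $\bigcap_l\fb_l$ is the Lie algebra of a torus of dimension $s$.
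\end{defn}

Lemma \ref{smooth} applies to a rigid gallery. Comparing dimensions, we see that its $GL_d$-orbit is open in its stratum.

\begin{prop}\label{rigid}
If $x$ is a cluster monomial with $s$ factors, then $U_x$ is carried by a rigid gallery of length $d^2-s$. Each of its flags is a direct sum of flags in the $s$ summands.
\end{prop}
\begin{proof}
Order the strands of all the factors together, breaking ties between copies of the same variable by a fixed numbering. At each time this merges the flags $G_j$ of the summands into one complete flag. The merged flags at times $j-1$ and $j$ are coordinate flags for the union of the bases of Proposition \ref{config}(1). Join them by a shortest gallery of coordinate flags. It has one step for each crossing.

For each repeated variable, choose one strand at time $0$. Its copies are adjacent in the order. Insert a gallery of coordinate flags that reverses these copies and then reverses them again.

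By Proposition \ref{words}, a summand of rank $d_a$ contributes $d_a^2-1$ steps. Two different variables contribute $2d_ad_b$ steps, and two copies of one variable contribute $2(d_a^2-1)+2$. The total is $d^2-s$.

An element of $\bigcap_l\fb_l$ is an endomorphism of $U_x$. Its blocks are therefore scalars between copies of one variable, and zero elsewhere. The reversal kills the blocks between different copies. What remains is a torus of dimension $s$.
\end{proof}

\subsection{The tree}
Let $B=TN$ be the upper triangular subgroup of $GL_d$. We also write $B$ for the standard flag and $B^-$ for the opposite one. Put $x_i(z)=1+zE_{i,i+1}$ and $y_i(z)=1+zE_{i+1,i}$, and let $\dot s_i$ be a signed permutation matrix for the $i$-th simple transposition.

\begin{prop}\label{tree}
For a variable $x$, the subspaces of $U_x$ have bases with entries in $\{0,\pm1\}$, after a change of basis of $\C^d$. If $D(U_x)\neq0$, it is a constant multiple of the value of a tree.
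\end{prop}
\begin{proof}
Take the rigid gallery of Proposition \ref{rigid}. It has $2\nu+d-1$ steps and a scalar stabilizer. We may assume that $F_0=B$.

Let $w_l$ be the permutation with $F_l\in Nw_lB/B$. Following \cite{De}, write $F_l=g_lB$ with $g_0=1$. At a step of type $i$, the matrix $g_{l-1}^{-1}g_l$ is one of:
\begin{itemize}
\item $x_i(z)\dot s_i$ with $z\in\C$, if $w_l>w_{l-1}$ (an ascent);
\item $\dot s_i$, if $w_l<w_{l-1}$ (a descent);
\item $y_i(z)$ with $z\in\C^*$, if $w_l=w_{l-1}$ (a stay, which requires $w_ls_i<w_l$).
\end{itemize}
Suppose there are $a$ ascents and $b$ stays. Since $w_L=1$, there are $a$ descents, so $2a+b=2\nu+d-1$.

The galleries from $B$ with the same $w_l$ form a variety $\C^a\times(\C^*)^b$, on which $B$ acts. The parameter of a stay is invariant under $N$. The torus $T$ scales it by the root joining $w_l(i)$ and $w_l(i+1)$.

The $B$-orbit of our gallery has dimension $\nu+d-1\le a+b$, which gives $a\le\nu$. Its $N$-orbit has dimension $\nu$ and lies in a copy of $\C^a$. Hence $a=\nu$ and $b=d-1$. Orbits of unipotent groups on affine varieties are closed, so the $N$-orbit fills this copy of $\C^a$. The $B$-orbit is dense, so the $d-1$ roots of the stays are linearly independent. They are therefore the edges of a tree on $\{1,\dots,d\}$.

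We can now use $B$ to set all ascent parameters to $0$ and all stay parameters to $1$. Moving the permutation matrices to the right gives
\[
U_j=\gamma_1\gamma_2\cdots\gamma_{h(j)}\,\operatorname{span}(e_a:a\in S_j)
\]
for some subsets $S_j$ and some non-decreasing function $h$. Here each $\gamma_h=1\pm E_{ab}$ belongs to one edge of the tree. Paths in a tree are unique, so the entries of these products are $0$ or $\pm1$.

Thus $D(U_x)$ is the top coefficient of a product of the operators $\prod_{a\in S_j}\psi_a(v_j)$ and $\gamma_h=\sum_m(\pm1)^mE_{ab}^{(m)}$, applied to $1$. Each wire must end with label $k$. On a tree this condition determines the label $m$ of every rung, so a single term survives. Its diagram consists of $d$ wires, joined by $d-1$ rungs along the edges of a tree, with legs attached. This diagram is a tree.
\end{proof}

\section{Planar networks}

\subsection{The ladder}
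Fix the dimensions $d_j$. Fix also a word $(i_1,\dots,i_L)$ with marks $l(j)$, such that each of the $n+1$ segments between its marks and its ends repeats a reduced word for the longest permutation $w_0$. With enough repetitions, any finite collection of galleries can be given this type and these marks by inserting trivial steps.

For $c\in\C^L$, put
\[
g_l(c)=y_{i_1}(c_1)\cdots y_{i_l}(c_l),\qquad u(c)=\bigotimes_j\,g_{l(j)}(c)\,(e_1\wedge\dots\wedge e_{d_j}).
\]
The corresponding configurations are dense in $\prod_jGr(d_j,d)$. So a section $f$ is determined by the polynomial $f(c)=f(u(c))$. We write $[c^m]$ for the coefficient of a monomial. The use of a network determinant as a generating function of webs goes back to \cite{FLL}.

\begin{lemma}\label{ladder}
If $[c^m]\,\mathsf D(u(c))$ is not zero, it is the value of a web.
\end{lemma}
\begin{proof}
Let $f_i=E_{i+1,i}$. The coefficient is obtained from a product of rungs $f_{i_l}^{(m_l)}$ between adjacent wires and of operators $\Psi_a=\psi_1(v_j)\cdots\psi_a(v_j)$, with $a=d_j$.

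By the Leibniz rule, $f_{a-1}\cdots f_1\psi_1(v_j)$ is $\psi_a(v_j)$ plus terms having a left factor $\psi_b(v_j)$ with $b<a$. Multiplication by $\Psi_{a-1}$ kills these terms, so
\[
\Psi_a=\Psi_{a-1}\,f_{a-1}\cdots f_1\,\psi_1(v_j).
\]
By induction, we only need rungs between adjacent wires and legs on the first wire. The legs occur in the order of the boundary vertices, so the diagram is planar.
\end{proof}

\subsection{Rigid galleries are extreme coefficients}
\begin{prop}\label{extreme}
Let $U$ be polystable and carried by a rigid gallery. There are $m\in\Z^L$ and a scaling of $u$ such that
\[
f(u)=[c^{em}]\,f(c)\qquad\text{for all }e\text{ and all }f\in\cS_e .
\]
In particular $D(U)=[c^m]\,\mathsf D(u(c))$.
\end{prop}
\begin{proof}
Extend the word by two reduced words for $w_0$. Let $Y$ be the variety of closed galleries of this longer type with $\bigcap_l\fn_l=0$. By Lemma \ref{smooth} it is smooth, with a normal crossing divisor $\partial$. Our rigid gallery, with the new steps trivial, is a point $G\in Y$.

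The locus where the last $2\nu$ steps are non-trivial is dense in $Y$. It parametrizes galleries $F_0,\dots,F_L$ together with a flag opposite to both $F_0$ and $F_L$. So $Y$ is irreducible. It contains the open set
\[
O\simeq SL_d\times^{T_0}\C^L,\qquad T_0=T\cap SL_d,
\]
formed by the translates of the galleries $F_l=g_l(c)B$ with extra flag $B^-$. Here $T_0$ scales $c_l$ by a simple root, and $\partial\cap O$ is given by $\prod_l c_l=0$. Let $c^{\gamma_1},\dots,c^{\gamma_q}$ be a basis of the group of $T_0$-invariant Laurent monomials. These are $SL_d$-invariant rational functions on $Y$.

\emph{A volume form.} Let $\cL$ be the equivariant square root of the canonical bundle of the flag variety. Consider the $\mathbb P^1$-bundle that adds the flag $F_l$. Its relative canonical bundle, twisted by the section $F_l=F_{l-1}$, is $\cL(F_l)\otimes\cL(F_{l-1})^{-1}$. Indeed, both have degree $-1$ on the fibres and are trivial on the section. So the log canonical bundle of the space of all galleries is $\cL(F_0)\otimes\cL(F_{\rm end})$.

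Closed galleries are the preimage of the diagonal, whose normal bundle has determinant $\cL^{-2}$. By adjunction, $\omega_Y(\partial)$ has a nowhere vanishing invariant section.

Contract this section with a basis of $\mathfrak{sl}_d$. We get a logarithmic form $\Theta$ of degree $q$. Since the only units on $\C^L$ are constants, restriction to $O$ gives
\begin{equation}\label{theta}
\Theta=\text{const}\cdot\dlog c^{\gamma_1}\wedge\dots\wedge\dlog c^{\gamma_q}.
\end{equation}

As a logarithmic form, $\Theta$ does not vanish at $G$. To see this we must check that $\mathfrak{sl}_d$ injects into the logarithmic tangent space at $G$. An element of the kernel stabilizes $G$, so it is semisimple, and it has weight zero on the normal line of each trivial step. The last $2\nu$ steps are trivial and their normal weights include all simple roots. So the element is zero.

\emph{A valuation.} Let $\delta_1,\delta_2,\dots$ be local equations at $G$ of the components of $\partial$. Give them positive weights that are linearly independent over $\Q$. Let $\val$ be the resulting monomial valuation on $\C(Y)$, centered on the stratum through $G$.

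We claim that $\val(c^\gamma)\ne0$ for every invariant monomial $c^\gamma\neq1$. Otherwise the residue of $c^\gamma$ is an invariant function on that stratum. The stratum has an open orbit, so the residue is a constant. Logarithmic vector fields do not decrease $\val$, so all coefficients of $\dlog c^\gamma$ in a logarithmic frame have positive valuation. By \eqref{theta} the same holds for $\Theta$. This contradicts the non-vanishing of $\Theta$ at $G$.

Thus $\val$ totally orders the invariant monomials. The monomials of $f(c)$, for $f\in\cS_e$, differ by invariant ones. So they too are totally ordered, compatibly with products.

Let $f,h\in\cS_e$ with $h(u)\ne0$. The function $f/h$ is regular at $G$ and is constant on its orbit. Hence $f/h-f(u)/h(u)$ has positive valuation. So $f(c)$ has no monomial below the lowest monomial of $h(c)$. At that monomial, its coefficient is $f(u)/h(u)$ times that of $h(c)$.

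By Lemma \ref{consec}, choose invariants $a$ and $b$ of degrees $e_0$ and $e_0+1$, both non-zero at $u$. Let $c^m$ be the ratio of the lowest monomials of $b(c)$ and $a(c)$. Applying the last remark to $fa^e$ and $b^e$ gives $[c^{em}]f(c)=\kappa^ef(u)$, with a constant $\kappa\ne0$ independent of $e$ and $f$. Rescaling $u$ absorbs $\kappa$.
\end{proof}

\subsection{Non-vanishing}
Stability only provides invariants of large degree that are non-zero at $U$. The next proposition brings the degree down to one.

\begin{prop}\label{indep}
Let $U^1,\dots,U^h$ be pairwise non-isomorphic polystable configurations with the same dimensions, each carried by a rigid gallery. Then $D(U^1),\dots,D(U^h)$ are linearly independent. In particular, each is non-zero.
\end{prop}
\begin{proof}
Let $m_1,\dots,m_h$ be given by Proposition \ref{extreme}. The evaluations $\chi_s(f)=[c^{em_s}]f(c)$ are ring homomorphisms on $\cS$, defined over $\Q$. We must show that they are independent on $\cS_1$.

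For each $s$, choose invariants of two consecutive degrees, with integer coefficients, on which $\chi_s$ is non-zero and the other $\chi_{s'}$ vanish. They exist by Lemma \ref{consec} and the separation of polystable configurations. For every large prime $p$, a product of their powers gives $f_s\in\cS_p$ with
\[
\chi_s(f_s)\not\equiv0\bmod p,\qquad\chi_{s'}(f_s)=0\quad(s'\ne s).
\]

Now work over $\mathbb F_p$. Let $Z$ be the Bott--Samelson variety of galleries of our type with $F_0=B$. It contains the affine space with coordinates $c$.

Its anticanonical bundle is the product of the divisors of trivial steps and the pullback, through $F_L$, of the bundle of weight $\rho$ \cite[Proposition 2.2.2]{BK}. The latter has a section that does not vanish on flags opposite to $B^-$. So there is a global anticanonical section whose divisor on our affine space is $\prod_lc_l=0$. Up to a constant, it equals $\bigwedge_lc_l\,\partial/\partial c_l$.

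The $(p-1)$-st power of this section defines a Frobenius splitting $\varphi$ of $Z$ \cite[Sections 1.3 and 2.2]{BK}. In coordinates,
\[
\varphi\Big(\sum_ma_mc^m\Big)=\sum_ma_{pm}c^m .
\]
It sends sections of the $p$-th power of a line bundle to sections of that bundle.

The map $\pi:Z\to\prod_jGr(d_j,d)$ satisfies $\pi_*\cO=\cO$. Indeed, each segment of the word contains $w_0$, and its Bott--Samelson map onto the flag variety has this property \cite[Theorem 3.3.4]{BK}. Consequently $\varphi(f_s)$ is a section of $\cO(1,\dots,1)$ over $\mathbb F_p$.

Over $\Q$, a section $f$ of $\cO(1,\dots,1)$ lies in $\cS_1$ if and only if it has weight zero and is invariant under the lower unitriangular group. The first condition prescribes the $T_0$-weight of the monomials of $f(c)$. The second says that $f(c)$ does not involve $c_1,\dots,c_{l(1)}$. The polynomial $\varphi(f_s)$ inherits both conditions from $f_s$.

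These conditions are a fixed system of linear equations with integer coefficients. So for large $p$, the section $\varphi(f_s)$ is the reduction of an integral element of $\cS_1$. The matrix $[c^{m_{s'}}]\varphi(f_s)=\chi_{s'}(f_s)$ is diagonal and invertible modulo $p$. Hence the $\chi_s$ are independent on $\cS_1$.
\end{proof}

\section{Mutations}

\subsection{Compatible determinants}
\begin{prop}\label{poisson}
Let $x\neq x'$ be variables in one extended cluster. Put $D=D(U_x)$ and $D'=D(U_{x'})$. Then $\{D,D'\}$ is a constant multiple of $DD'$.
\end{prop}
\begin{proof}
Use the gallery of Proposition \ref{rigid} in $\C^d\oplus\C^{d'}$, and let $u$ be the tensor of $U_x\oplus U_{x'}$. We have $\mathsf D(u)=\pm DD'$. Call a step \emph{mixed} if it exchanges strands of the two summands. There are $2dd'$ mixed steps.

\emph{Reformulation.} Let $H=\Hom(\C^{d'},\C^d)$ and $H'=\Hom(\C^d,\C^{d'})$. Let $e_\al$ and $f_\al$ be bases of $H$ and $H'$ that are dual for the trace form.

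On the exterior algebra, let $\theta_{ai}$ and $\theta^*_{ai}$ be the creation and annihilation operators for the coordinate $a$ and the position $i$. For $i\ne j$, $a\le d$ and $b>d$, they satisfy
\[
\theta_{ai}\theta^*_{aj}\cdot\theta_{bj}\theta^*_{bi}=-\,\theta_{ai}\theta^*_{bi}\cdot\theta_{bj}\theta^*_{aj}.
\]
Summing over $a$ and $b$ gives
\[
\sum_{i<j}\partial_{ij}D\,\partial_{ji}D'=\pm\sum_\al\mathsf D(A_\al),\qquad A_\al=\sum_{i<j}e_\al^{(i)}f_\al^{(j)}u .
\]
We show that this is a multiple of $DD'$. The other half of \eqref{bracket} follows by exchanging $x$ and $x'$.

\emph{An adapted basis.} The subspaces $H\cap\fn_l$ change only at mixed steps. Around the closed gallery they gain a dimension $dd'$ times and lose one $dd'$ times. The annihilator of $H\cap\fn_l$ is $H'\cap\fn_l$. Since $\bigcap_l\fn_l=0$, the subspaces $H\cap\fn_l$ have zero intersection and span $H$.

With their inclusions, they form a representation of a cyclic quiver, which is a sum of strings and bands. A band would lie in all of them, so there is none. A string is a single vector of $H$, present along a cyclic interval of values of $l$. There is one string for each gain. These $dd'$ vectors span $H$, so they are a basis, which we take as the $e_\al$.

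Say that $\al$ is \emph{alive} on its interval, and is \emph{born} at the step where the interval begins. Then $e_\al\in\fn_l$ when $\al$ is alive, and $f_\al\in\fn_l$ when it is not. Therefore $e_\al^{(j)}u=0$ if $\al$ is alive at the mark $l(j)$, and $f_\al^{(j)}u=0$ otherwise.

\emph{Reduction to first order.} Put $h_\al=[e_\al,f_\al]$. Let $J$ be the set of $j$ whose marks come after the birth of $\al$. We claim that
\begin{equation}\label{first}
\mathsf D(A_\al)=-\,\mathsf D\Big(\sum_{j\in J}h_\al^{(j)}u\Big).
\end{equation}
If $\al$ is alive at $l=0$, only the terms of $A_\al$ with $j\in J$ and $\al$ not alive at $l(i)$ survive. Hence
\[
A_\al=e_\al^{\rm tot}\sum_{j\in J}f_\al^{(j)}u-\sum_{j\in J}h_\al^{(j)}u .
\]
If $\al$ is not alive at $l=0$, then
\[
A_\al=\sum_{i\notin J}e_\al^{(i)}f_\al^{\rm tot}u=f_\al^{\rm tot}\sum_{i\notin J}e_\al^{(i)}u+\sum_{i\notin J}h_\al^{(i)}u .
\]
In both cases \eqref{first} follows from \eqref{equiv}, because $e_\al$, $f_\al$ and $h_\al$ have trace zero.

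\emph{Rigidity.} Let $X_l\in\gl_d\oplus\gl_{d'}$ be the sum of the $h_\al$ born at or before step $l$. At the birth of $\al$, both $e_\al$ and $f_\al$ lie in the parabolic subalgebra $\fb_{l-1}+\fb_l$, and so does $h_\al$. As that step is mixed, $h_\al$ preserves the current flags of both summands. Moreover $X_0=0$, and $X_L=\sum_\al h_\al$ is a scalar on each summand.

So moving the $l$-th flag by $X_l$ gives a first order deformation of the closed gallery of each summand, inside its stratum. These two galleries are rigid. Hence there is $X\in\gl_d\oplus\gl_{d'}$ such that $X_l-X$ preserves the $l$-th flags of both summands for every $l$.

It follows that $\sum_jX_{l(j)}^{(j)}u$ differs from $X^{\rm tot}u$ by a multiple of $u$. By \eqref{first} and \eqref{equiv}, $\sum_\al\mathsf D(A_\al)$ is a multiple of $\mathsf D(u)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We show by induction along mutations that $D(U_x)$ is a non-zero multiple of $x$. For a Pl\"ucker coordinate this is Example \ref{ex}, so it holds in the initial extended cluster.

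Assume that it holds for an extended cluster $x_1,x_2,\dots$, and consider a mutation $x_1x_1'=\Pi$, where $\Pi$ is the exchange binomial. Let $f=D(U_{x_1'})$. It is non-zero by Propositions \ref{rigid} and \ref{indep}, and it has the same multidegree as $x_1'$.

Expand $f$ as a Laurent polynomial in $x_1,x_2,\dots$. For $a\ne1$, the variables $x_a$ and $x_1'$ lie in one extended cluster. By Proposition \ref{poisson} and the induction hypothesis, $\{x_a,f\}$ is a multiple of $x_af$. So the ratio $\mu$ of any two monomials of $f$ satisfies $\{x_a,\mu\}=0$ for all $a\neq1$.

This ratio has multidegree zero. The Laurent monomials of multidegree zero form a lattice of rank $k(n-k)+1-n=(k-1)(n-k-1)$. By compatibility of the bracket, the $\hat y_b$ are independent in this lattice, so they span it over $\Q$. By compatibility again, $\mu$ is a rational power of $\hat y_1$, which does not involve $x_1$. Therefore
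\[
f=x_1^{e}\,P(x_2,x_3,\dots)
\]
for an integer $e$ and a Laurent polynomial $P$. Choose a monomial $z$ in $x_2,x_3,\dots$ such that $zP$ is a polynomial.

Suppose that $e\ge0$. Then $zf$ is a linear combination of monomials $z'$ of the old extended cluster, all of one multidegree. By induction, each $z'$ is proportional to $D(U_{z'})$. Also $zf$ is proportional to $D(U_{zx_1'})$, and $zx_1'$ is a cluster monomial different from all the $z'$. This contradicts Proposition \ref{indep}.

Hence $e<0$. Since $f$ is also a Laurent polynomial in the new cluster, $\Pi$ divides $zP$ as a polynomial in $x_2,x_3,\dots$. So $x_1'$ divides $zx_1^{-e}f$ in $R$. It is prime and does not divide any $x_a$, so it divides $f$. The degrees agree, so $f$ is a non-zero multiple of $x_1'$. This completes the induction.

Parts (1) and (2) now follow from Propositions \ref{config} and \ref{tree}. A cluster monomial $x$ is proportional to $D(U_x)$ by multiplicativity of the determinant. Part (3) follows from Propositions \ref{rigid} and \ref{extreme} and Lemma \ref{ladder}.\qed

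\section{Application: determinant formulas for the $T$-system}

The solution in \cite{DF} relies on the expression of $T_{\al,j,\tau}$ as a determinant in the $T_{1,j',\tau'}$. Theorem \ref{main} extends this to all clusters.

\begin{cor}
Consider the $A_r$ $T$-system in the strip $0\le j\le n-k$, with $k=r+1$, $n\geq 2k$ and boundary values $1$. Up to a non-zero constant, every cluster variable of rank $d$ is a $kd\times kd$ determinant whose entries are $0$ or of the form $\pm T_{1,j,\tau}$.
\end{cor}
\begin{proof}
Consider the linear forms $\xi_a=\det(v_a,\dots,v_{a+k-2},\,\cdot\,)$ for $1\le a\le k$. Their matrix on $v_k,\dots,v_{2k-1}$ is triangular, with frozen variables on the diagonal. When the frozen variables are $1$, they are therefore unimodular coordinates on $V$. By \eqref{Tdelta}, each $\xi_a(v_i)$ is $0$ or $\pm T_{1,j,\tau}$. Write $D(U_x)$ in these coordinates and in the bases of Theorem \ref{main}(1).
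\end{proof}

\section{Conclusion}

Every cluster of the $A_r$ $T$-system is described by networks. A variable of rank $d$ is encoded by a periodic sequence with $d^2-1$ crossings, and its determinant can be read either as a tree or as a planar web.

One part of the question in \cite{DF} is not answered here. The state sums of our networks contain signs, so they do not give a new proof of Laurent positivity, which is known from \cite{LS}. We have also not determined the constant factors in Theorem \ref{main}.

We have not addressed the converse statements in \cite{FP}, which would single out the cluster variables among all diagrams. Sections 3--5 apply to any chain with $\Ext^1(M,M)=0$. Deciding which sequences come from cluster variables therefore includes the question of whether all such chains can be reached by mutations.

Finally, $D(U)$ still makes sense when the coordinates of the $v_j$ are matrices. This gives a candidate non-commutative version of every cluster variable, and it would be interesting to find the exchange relations that it satisfies.

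\begin{thebibliography}{CKM}
\bibitem[BCG]{BCG} E. Banaian, E. Catania, C. Gaetz, M. Moore, G. Musiker and K. Wright, \emph{Twists, higher dimer covers, and web duality for Grassmannian cluster algebras}, arXiv:2507.15211.
\bibitem[BW]{BW} J. Birman and R. Williams, \emph{Knotted periodic orbits in dynamical systems I: Lorenz's equations}, Topology 22 (1983).
\bibitem[BK]{BK} M. Brion and S. Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.
\bibitem[BR]{BR} M. Butler and C. M. Ringel, \emph{Auslander--Reiten sequences with few middle terms and applications to string algebras}, Comm. Algebra 15 (1987).
\bibitem[CKM]{CKM} S. Cautis, J. Kamnitzer and S. Morrison, \emph{Webs and quantum skew Howe duality}, Math. Ann. 360 (2014).
\bibitem[De]{De} V. Deodhar, \emph{On some geometric aspects of Bruhat orderings I}, Invent. Math. 79 (1985).
\bibitem[DF]{DF} P. Di Francesco, \emph{The solution of the $A_r$ T-system for arbitrary boundary}, arXiv:1002.4427.
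\bibitem[DK]{DK} P. Di Francesco and R. Kedem, \emph{Positivity of the T-system cluster algebra}, arXiv:0908.3122.
\bibitem[FP]{FP} S. Fomin and P. Pylyavskyy, \emph{Tensor diagrams and cluster algebras}, Adv. Math. 300 (2016).
\bibitem[Fr]{Fr} C. Fraser, \emph{Braid group symmetries of Grassmannian cluster algebras}, Selecta Math. 26 (2020).
\bibitem[FLL]{FLL} C. Fraser, T. Lam and I. Le, \emph{From dimers to webs}, Trans. Amer. Math. Soc. 371 (2019).
\bibitem[FrP]{FrP} C. Fraser and P. Pylyavskyy, \emph{Tensor diagrams and cluster combinatorics at punctures}, arXiv:2107.13069.
\bibitem[GLS]{GLS} C. Geiss, B. Leclerc and J. Schr\"oer, \emph{Factorial cluster algebras}, Doc. Math. 18 (2013).
\bibitem[GSV]{GSV} M. Gekhtman, M. Shapiro and A. Vainshtein, \emph{Cluster algebras and Poisson geometry}, Amer. Math. Soc., 2010.
\bibitem[GP]{GP} I. Gelfand and V. Ponomarev, \emph{Indecomposable representations of the Lorentz group}, Russian Math. Surveys 23 (1968).
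\bibitem[GL]{GL} J. Grabowski and S. Launois, \emph{Graded quantum cluster algebras and an application to quantum Grassmannians}, Proc. London Math. Soc. 109 (2014).
\bibitem[JKS]{JKS} B. T. Jensen, A. King and X. Su, \emph{A categorification of Grassmannian cluster algebras}, Proc. London Math. Soc. 113 (2016).
\bibitem[Ki]{Ki} A. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. 45 (1994).
\bibitem[Kr]{Kr} H. Krause, \emph{Maps between tree and band modules}, J. Algebra 137 (1991).
\bibitem[LZ]{LZ} B. Leclerc and A. Zelevinsky, \emph{Quasicommuting families of quantum Pl\"ucker coordinates}, Amer. Math. Soc. Transl. 181 (1998).
\bibitem[LS]{LS} K. Lee and R. Schiffler, \emph{Positivity for cluster algebras}, Ann. of Math. 182 (2015).
\bibitem[Sch]{Sch} A. Schofield, \emph{Semi-invariants of quivers}, J. London Math. Soc. 43 (1991).
\bibitem[Sc]{Sc} J. Scott, \emph{Grassmannians and cluster algebras}, Proc. London Math. Soc. 92 (2006).
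\bibitem[ZTZ]{ZTZ} W. T. Zhang, R. Z. Tang and J. X. Zhao, \emph{Web diagrams of cluster variables for Grassmannian $Gr(4,8)$}, arXiv:2507.18432.
\end{thebibliography}

\end{document}
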